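\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\Dmm}{\mathcal D^{\mathrm{mm}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Bdiv}{B_{\mathrm{div}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
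\newtheorem{prop}{Proposition}
\newtheorem{propdf}{Proposition-Definition}
\newtheorem*{known}{Known results}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\title{Log adjunction: geography and effectiveness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For fibers of bounded moduli type, the maximal moduli part of adjunction is piecewise linear in the boundary, with uniform walls, and becomes effectively b-semiample after adding any positive multiple of the canonical polarization. Its Iitaka dimension is the Kodaira dimension of the fiber plus the variation of the source. This settles Shokurov's two conjectures on the maximal moduli part; two of their assertions have to be corrected. For unbounded fibers of fixed Iitaka volume, effectiveness is reduced to the lc-trivial case, and is proved when the Iitaka fibration has relative dimension at most $2$.
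\end{abstract}

The ground field is $\C$. The algebraic closure of a function field over $\C$ is abstractly isomorphic to $\C$, so all results apply to geometric generic fibers as well. We use the language of \cite{Sh}. A b-divisor is {\em b-free\/} if it equals $\overline D$ for a base point free Cartier divisor $D$ on some projective model. We abbreviate weakly lc to wlc, and often omit pull-backs from the notation.

First we fix the objects.

\begin{df}\label{df-marked}
A {\em marked fibration\/} $(X/Z,S)$ is a contraction $f\colon X\to Z$ of normal projective varieties with a reduced horizontal divisor $S=S_1+\dots+S_r$, such that the geometric generic fiber $(F,S_F)$ is log smooth. The $S_i$ may be reducible or zero. The fibration has {\em type\/} $(d,r,c)$ if $\dim F=d$ and $F$ carries a very ample divisor $A$ with $A^d\le c$ and $S_F\cdot A^{d-1}\le c$.

For $b\in[0,1]^r$ put $B=\sum b_iS_i$. Let $\fN$ be the set of $b$ for which $K_F+B_F$ is pseudo-effective. For $b\in\fN$, let $\Dmm(b)$ be the maximal moduli part \cite[Proposition-Definition~1]{Sh} attached to a wlc model of the generic fiber $(X_\eta,B_\eta)$. Relative canonical divisors are always computed with one rational top form on $X_\eta$.
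\end{df}

This involves no loss of generality. A wlc generic fiber is a wlc model of its log resolution, taken with multiplicity $1$ in the exceptional divisors, and $\Dmm$ is unchanged by Stein factorization.

We use the construction of $\Dmm$ in the following form. Every vertical prime b-divisor of $X$ lies over a prime b-divisor $W$ of $Z$. Let $T$ be the spectrum of the valuation ring of $W$, with closed point $w$. The maximal pair can be built over a model of $Z$ on which $W$ is an invariant divisor. Over $T$ it is an lc pair $(V,C+V_{w,\red})$, where $C$ is horizontal, the log canonical divisor is nef over $T$, and the generic fiber is a wlc model of $(X_\eta,B_\eta)$. Then
\begin{equation}\label{eq-local}
\Dmm(b)=\overline{K_V+C+V_{w,\red}-f^*(K_T+w)}\qquad\text{over }T.
\end{equation}

\begin{df}\label{df-good}
A pair $(X',B')$ with $B'\ge0$, projective over a smooth variety $Z'$, is {\em locally stable\/} if $(X',B'+f'^*H)$ is lc for every reduced snc divisor $H$, locally on $Z'$. It is {\em stable\/} if moreover $K_{X'}+B'$ is ample over $Z'$.

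A {\em good family\/} for $b\in\fN$ is a locally stable pair over a smooth projective $Z'$ dominating $Z$, such that
$$
M=K_{X'/Z'}+B'
$$
is nef over $Z'$ and the generic fiber is a wlc model of the base change of $(X_\eta,B_\eta)$. For rational $b$, let $X'\stackrel g\to Y\stackrel h\to Z'$ be the relative ample model. Write $M\sim_\Q g^*L$ and put
$$
\kappa=\dim Y-\dim Z',\qquad P=h_*(L^{\kappa+1}).
$$
Thus $\kappa$ is the Kodaira dimension of the generic fiber. The degree of $L^\kappa$ on the generic fiber of $h$ is its {\em Iitaka volume}.
\end{df}

We say that an lc-trivial fibration $g\colon(X',B')\to Y$ has {\em adjunction index\/} $q$ if its moduli b-divisor $\sM$ can be chosen so that $q\sM$ is b-free and
$$
q(K_{X'}+B')\sim q\,g^*(K_Y+\Bdiv+\sM_Y).
$$
We do not require $q$ to be minimal. The property depends only on the generic fiber of $g$, and $\sM$ commutes with generically finite base change \cite{Am}.

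\begin{known}
The following three facts are used throughout.
\begin{description}
\item[\rm (A)] An lc pair with an $\R$-boundary, projective over a quasi-projective variety, has a relative good minimal model if its log canonical divisor is relatively pseudo-effective. If this divisor is relatively nef, it is relatively semiample \cite[Theorem~11.1]{O}, \cite[Theorem~1.1]{HJL}.
\item[\rm (B)] An lc-trivial fibration with an effective rational boundary has some adjunction index \cite[Theorem~1.5]{BFMT}.
\item[\rm (C)] A locally stable pair is flat with slc fibers. Local stability and $K_{X'/Z'}+B'$ commute with base change \cite[4.8, 4.54, 4.55]{K23}. For a stable family with rational boundary over a projective base, $L$ is nef \cite{Fu}, and $P$ is the pull-back of an ample class on the projective coarse moduli space \cite{KP,PX}.
\end{description}
\end{known}

Statement (A) takes the place of the LMMP assumption of \cite{Sh}.

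\begin{propdf}[Canonical polarization]\label{pd}
For every $b\in\fN$ good families exist, and the pull-back of $\Dmm(b)$ to each of them is $\overline M$.

For rational $b$ there is a $\Q$-Cartier b-$\Q$-divisor $\sP(b)$ of $Z$, the {\em canonical polarization}, whose pull-back to the base of each good family is $\overline P$. It is defined up to $l^{\kappa+1}$-linear equivalence. Here $l$ is the least positive integer such that $l(K+B)$, on a wlc model of the generic fiber, is linearly equivalent to the pull-back of a Cartier divisor from the lc model.

On the rational points of each open simplex of a suitable rational triangulation of $\fN$, the class of $\sP(b)$ is a polynomial in $b$ of degree $\le\kappa+1$. This defines $\sP(b)$ for real $b$, up to $\R$-linear equivalence.
\end{propdf}

The proof is given after Proposition~\ref{stable}. For $\kappa=d$ the class $\sP$ is the CM polarization of the moduli of stable pairs. For $\kappa=0$ it is the moduli part on the base. In general it is, up to a positive factor, the leading term of $\det f'_*\sO(mM)$.

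Conjecture~1 of \cite{Sh} asserts that $\Dmm+a\sP$ is b-semiample for all real $a>0$, effectively so for bounded moduli type, and that the Iitaka dimension of $\Dmm$ is at least $\kappa$ plus the variation. Conjecture~2 asserts that $\Dmm$ is piecewise linear in the boundary, and more precisely that it is linear on the closed polyhedra of the wlc geography \cite{ShCh} of the generic fiber. The last assertion of each conjecture fails as stated.

\begin{ex}\label{exs}
(1) Let $C$ be a curve of genus $2$, let $X=C\times\PP^1\to Z=\PP^1$, and let $S$ be the graph of a finite map $\varphi\colon C\to\PP^1$. On the generic fiber $K+bS$ is ample for all $b\in[0,1]$, so its geography has no wall inside $(0,1)$.

Let $j\ge2$ be the largest ramification index of $\varphi$ over a point $z$. By inversion of adjunction, $(X,bS+f^*z)$ is lc exactly for $b\le1/j$. For such $b$, (\ref{eq-local}) gives $\Dmm(b)=\overline{K_{X/Z}+bS}$ over $z$. For $b>1/j$ this equality is impossible, because the pair in (\ref{eq-local}) is lc. So $\Dmm$ has a wall at $1/j$. These are Hassett's walls \cite{Ha}. Since $\varphi$ can have arbitrarily many different ramification indices over different points, the number of walls is not bounded in terms of $d$ and $r$ alone.

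(2) The pairs $(\PP^1,[\infty]+\frac13([0]+[1]+[z]))$ have variation $1$, but their moduli part is torsion (see Theorem~\ref{iitaka}). This example is known; see, e.g., \cite{Se}.
\end{ex}

The walls are nevertheless determined by the moduli type.

\begin{thm}[Geography and effectiveness]\label{main}
Fix $d,r,c$.
\begin{description}
\item[\rm (1)] There is a finite rational triangulation of $[0,1]^r$ such that, for every marked fibration of type $(d,r,c)$, the set $\fN$ is a union of closed simplices and $\Dmm$ is affine on each of them. All $\Dmm(b)$, $b\in\fN$, are stable over one model of $X$.
\item[\rm (2)] For every $b\in[0,1]^r$ and every real $a>0$ there is a finite set $\Gamma$ of positive real numbers such that, for every marked fibration of type $(d,r,c)$ with $b\in\fN$,
$$
\Dmm(b)+a\sP(b)\sim_\R\sum_k\gamma_k\sF_k,\qquad \gamma_k\in\Gamma,\quad \sF_k\text{ b-free}.
$$
\item[\rm (3)] If $b$ and $a$ are rational, there is a positive integer $m=m(d,r,c,b,a)$ such that $m(\Dmm(b)+a\sP(b))$ is b-free for all these fibrations.
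\end{description}
\end{thm}

Nothing here depends on the base $Z$, not even on its dimension. Every marked fibration has some type, so $\Dmm(b)+a\sP(b)$ is always b-semiample.

In the next result the fibers need not be bounded.

\begin{thm}\label{volume}
Fix positive integers $d,q$, a finite set $\Phi\subset[0,1]\cap\Q$, and positive rational numbers $v,a$. There is a positive integer $m$ with the following property. Let $(X/Z,S)$ be a marked fibration of relative dimension $d$, and let $b\in\fN$ have entries in $\Phi$. Suppose that the generic fiber has Iitaka volume $v$ and that the relative Iitaka fibration of its wlc model has adjunction index $q$. Then $m(\Dmm(b)+a\sP(b))$ is b-free.
\end{thm}

\begin{cor}\label{cor-volume}
If $\kappa\ge d-2$, then $m(\Dmm(b)+a\sP(b))$ is b-free for some $m$ depending only on $\dim X,\Phi,v,a$. The effective adjunction conjecture \cite[Conjecture~7.13]{PSh} implies the same for all $\kappa$.
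\end{cor}

\begin{proof}
That conjecture says that $q$ can be chosen in terms of $\dim X$ and $\Phi$. It is known in relative dimension $1$ \cite[Theorem~8.1]{PSh}, and in relative dimension $2$ by \cite[Theorem~1.4]{ABB} and \cite[Theorem~C]{EFGMS}.
\end{proof}

To correct the assertion about variation we use Koll\'ar's sources. Take a dlt good minimal model of the geometric generic fiber. Among the model itself and its lc centers, take a minimal one $V$ that dominates the lc model, and let $B_V$ be given by adjunction. The crepant birational class of $(V,B_V)$ is independent of the choices \cite[4.45]{K13}; we call it the {\em source}. Its variation $\Var(V,B_V)$ is the least transcendence degree over $\C$ of an algebraically closed subfield of $\overline{\C(Z)}$ over which some wlc pair in this class is defined. If the fiber is klt, or of log general type, the source is the whole minimal model.

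\begin{thm}\label{iitaka}
For rational $b\in\fN$,
$$
\kappa(\sP(b))=\Var(V,B_V),\qquad \kappa(\Dmm(b))=\kappa+\Var(V,B_V).
$$
\end{thm}

\begin{cor}\label{cor-add}
Let $(X,B)$ be a projective lc pair with rational boundary and $X\to Z$ a contraction to a smooth projective variety with $\kappa(Z)\ge0$. If the generic fiber has Kodaira dimension $\kappa\ge0$ and source $(V,B_V)$, then $\kappa(X,K_X+B)\ge\kappa+\Var(V,B_V)$.
\end{cor}

\begin{proof}
We may assume that $(X,B)$ is log smooth. By (\ref{eq-local}) and the lc property, the trace on $X$ of $\Dmm+f^\circ\mathbb K_Z$ is at most $K_X+B$. So multiplication by an $m$-canonical form of $Z$ embeds the sections of $m\Dmm$ into those of $m(K_X+B)$.
\end{proof}

The closest earlier work is that of Filipazzi and Spicer. They treat locally stable families with rational boundary, with $\det f'_*\sO(mM)$ in place of $\sP$, and deduce the noneffective semiampleness from the lc-trivial case \cite[Theorem~1.5]{FS}, which is now (B). They also prove the inequality with variation for klt fibers over a curve \cite[Theorem~1.2]{FS}. Without boundary, positivity results of this kind go back to Kawamata \cite{Ka}; for stable pairs see \cite{KP,PX}. The nef property of $\Dmm$ is due to \cite{ACSS}. For fibers of log general type, wall crossing was constructed in \cite{Ha,ABIP,MZ}. What we add is effectiveness, the uniform geography for real boundaries in every Kodaira dimension, and the formula with the source.

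The proofs use two standard lemmas.

\begin{lem}\label{compare}
Let $T$ be as in (\ref{eq-local}), and let $V,V'$ be birational normal schemes, flat and projective over $T$. Let $C,C'\ge0$ be such that $N=K_V+C+V_{w,\red}$ and $N'=K_{V'}+C'+V'_{w,\red}$ are $\R$-Cartier. Suppose that $(V,C+V_{w,\red})$ is lc, that $N$ is nef over $T$, and that $\overline N\le N'$ in the horizontal prime divisors of $V'$. Then $\overline N\le\overline{N'}$.
\end{lem}

\begin{proof}
On a common resolution put $E=N'-N$. Each vertical prime divisor of $V'$ has multiplicity $\ge1$ in $C'+V'_{w,\red}$ and multiplicity $\le1$ in the codiscrepancy of the lc pair. So the push-forward of $E$ to $V'$ is effective. Since $-E$ is nef over $V'$, the negativity lemma gives $E\ge0$.
\end{proof}

\begin{lem}\label{descent}
Let $\pi\colon X'\dashrightarrow X$ be dominant, and let $e$ be the degree over $\C(X)$ of its algebraic closure in $\C(X')$. If $\sD$ is a $\Q$-Cartier b-$\Q$-divisor of $X$ and $\pi^*\sD$ is b-free, then $e\sD$ is b-free.
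\end{lem}

\begin{proof}
Choose models such that $\sD=\overline D$, $\pi$ is a morphism and $\pi^*D$ is free. Let $X'\to X''\to X$ be the Stein factorization. The sections of $\pi^*D$ are rational functions on $X''$, so the pull-back of $D$ to $X''$ is free. A general member misses the fiber over a given point $x\in X$. Its push-forward is linearly equivalent to $eD$ and misses $x$.
\end{proof}

In the same way, by Stein factorization and norms, $\pi^*$ is injective on $\R$-Cartier b-divisors modulo $\sim_\R$. For generically finite $\pi$, a b-divisor is $\R$-Cartier if its pull-back is.

\begin{prop}\label{chambers}
For a marked fibration there are a smooth alteration $Z_1\to Z$ and a finite rational triangulation of $\fN$ with the following property. For each closed simplex $\sigma$ there are a variety $X_\sigma/Z_1$ and an affine function $b\mapsto B_\sigma(b)$ such that $(X_\sigma,B_\sigma(b))$ is a good family for all $b\in\sigma$.
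\end{prop}

\begin{proof}
By semistable reduction \cite{AK,ALT} there is a smooth model $X_1/Z_1$ of the base change which is log smooth and locally stable with the boundary $S+E$. Here $S$ denotes the birational transform and $E$ the sum of the horizontal exceptional divisors. Put $B_1(b)=\sum b_iS_i+E$. A wlc model of $(X_1,B_1(b))$ over $Z_1$ is also one of $(X_1,B_1(b)+f^*H)$. Hence it is a good family.

So it is enough to prove the following claim, whose proof is that of \cite[Lemma~7.1]{BCHM}. Let $X$ be $\Q$-factorial, klt and projective over $U$, and let $\fQ$ be a rational polytope of lc boundaries. Then the $B\in\fQ$ with $K+B$ pseudo-effective over $U$ are covered by finitely many rational polytopes, each with a common $\Q$-factorial klt wlc model over $U$.

The boundaries for which a given such model is wlc form a rational polytope \cite[Proposition~3.2]{Bi}, so we only need finitely many models. Use induction on $\dim\fQ$. By compactness we may work near one pseudo-effective $B_0$. By (A) and \cite[Theorem~1.7]{HH}, some $(K+B_0)$-MMP ends with a good minimal model. Its steps are negative for nearby $B$ as well. So, after shrinking $\fQ$, we may assume that $K+B_0$ is semiample over $U$, with ample model $U'$.

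Over $U'$ the divisor $K+(1-t)B_0+tB'$ is $\R$-linearly equivalent to $t(K+B')$. By induction, finitely many wlc models over $U'$ serve all $B'\in\partial\fQ$ that are pseudo-effective over $U'$. These models are crepant for $B_0$. At the finitely many vertices of their polytopes, $K+B'$ is semiample over $U'$. Hence there is $t_0>0$ such that they are wlc models over $U$ for $(1-t)B_0+tB'$ whenever $t\le t_0$. This covers all pseudo-effective boundaries near $B_0$.
\end{proof}

Next we compare a good family with stable families. Let $(X,B)\to Z$ be a good family with rational $B$, and let $g,h,Y$ be as in Definition~\ref{df-good}. Let $q$ be an adjunction index of $g$, and let $\Lambda\subset|q\sM|$ be a base point free subsystem. For $\sG\in\Lambda$ put
\begin{equation}\label{eq-delta}
\Delta=\Bdiv+\tfrac1q\sG_Y\ge0,\qquad\text{so that}\qquad qM\sim q\,g^*(K_{Y/Z}+\Delta).
\end{equation}

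\begin{prop}\label{stable}
For a closed point $z\in Z$ and a general $\sG\in\Lambda$, the pair $(Y,\Delta)$ is stable over $\Spec\sO_{Z,z}$. In particular, $h$ is flat with reduced $S_2$ fibers.
\end{prop}

\begin{proof}
Let $H$ be an snc divisor having $z$ as a stratum. Since $(X,B+f^*H)$ is lc, its divisorial part on $Y$, namely $\mathbb B_{\mathrm{div}}+\overline{h^*H}$, has multiplicities $\le1$. Take a log resolution of $Y$ over which $\sM$ is stable and on which this b-divisor has snc trace. By Bertini's theorem, adding $\frac1q\sG$ to that trace keeps it lc. The resulting pair is crepant to $(Y,\Delta+h^*H)$, which is therefore lc. Hence the fiber over $z$ has pure dimension $\kappa$ \cite[Lemma~2.12]{ACSS}, and \cite[Theorem~4.54]{K23} applies.
\end{proof}

\begin{proof}[Proof of Proposition-Definition~\ref{pd}]
Good families exist by Proposition~\ref{chambers}. Given two of them, pull both back to a smooth base dominating the two bases. Lemma~\ref{compare}, applied in both directions over each prime b-divisor of that base, shows that they have the same $\overline M$. So it is enough to consider one good family over an alteration $Z_1\to Z$, and we may take $\C(Z_1)/\C(Z)$ Galois.

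Let $W_1$ be a prime b-divisor of $Z_1$ lying over $W$, and let $T_1\to T$ be the map of their valuation spectra. Normalize the base change to $T_1$ of the pair in (\ref{eq-local}), and take its special fiber reduced. By the Hurwitz formula this pair is lc, and the divisor (\ref{eq-local}) formed with it is the pull-back of $\Dmm(b)$. By Lemma~\ref{compare} it equals $\overline M$ over $T_1$. This proves the first assertion.

Let $b$ be rational. Since $h$ is flat with reduced $S_2$ fibers, $Y$ and $L$ commute with every base change to a smooth variety for which the generic fibers stay normal. The class $P$ is the Deligne pairing $\langle L,\dots,L\rangle$, so it commutes with such base changes too (see \cite[Appendix~A]{BE} for these pairings). On the lc model $Y_\eta$ over $\C(Z)$ we have the line bundle $\sO(lL_\eta)$, the direct image of $\sO(l(K+B))$. Its pairing is a line over $\C(Z)$. A nonzero vector $\lambda$ of this line represents $l^{\kappa+1}P$ by a $\Q$-divisor on the base of every good family, compatibly with base change. Thus $\overline P$ is Galois invariant, and it descends to $\sP(b)$. Another choice of $\lambda$ changes $l^{\kappa+1}\sP(b)$ by a principal divisor.

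Finally, let $\sigma$ be a simplex of Proposition~\ref{chambers}, with vertices $b^i$. The divisors $M(b^i)$ on $X_\sigma$ are semiample over $Z_1$. Hence all interior points $b=\sum w_ib^i$ have the same ample model $Y$, and $L(b)=\sum w_iL_i$, where $M(b^i)\sim_\Q g^*L_i$. So $P(b)$ is a polynomial of degree $\le\kappa+1$. Its value at a real $b$ does not depend on the triangulation, because every open rational simplex containing $b$ contains a neighborhood of $b$ in the least rational affine subspace through $b$.
\end{proof}

Return to (\ref{eq-delta}), with $\sG$ general for a given point $z$. The generic fiber of $(Y/Z,\Delta)$ is an lc pair with ample log canonical divisor. Let $\sD_\Delta$ and $\sP_\Delta$ be its own maximal moduli part and canonical polarization. Take $L=K_{Y/Z}+\Delta$, and compute $P$ and $\sP_\Delta$ with the same vector $\lambda$ in the pairing of a Cartier multiple of $L_\eta$. The next statement is a version of the minimizing property of stable limits due to Wang and Xu \cite{WX}.

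\begin{prop}\label{minorant}
The b-divisors $\overline L-\sD_\Delta$ and $\overline P-\sP_\Delta$ are effective. They vanish in every prime b-divisor whose center in $Z$ contains $z$. Moreover, $\sP_\Delta$ and $\sD_\Delta+a\sP_\Delta$ are b-semiample for every rational $a>0$.
\end{prop}

\begin{proof}
Over a smooth alteration $Z_2\to Z$ the generic fiber extends to a stable family $(Y_2,\Delta_2)$, namely the ample model of a good family. Let $L_2,P_2$ be its divisors.

Let $T$ correspond to a prime b-divisor of $Z_2$. The scheme $Y_T$ is normal with reduced special fiber, and the pull-back of $L$ is $K_{Y_T/T}+\Delta_T$ with $\Delta_T\ge0$. Indeed, this can be checked on the smooth locus of $Y_T/T$, whose complement has codimension $\ge2$. By Lemma~\ref{compare}, the vertical divisor $E=L-L_2$ on a common resolution is effective. If the center in $Z$ contains $z$, then $(Y_T,\Delta_T)$ is stable too, and the same lemma gives $E=0$. The multiplicity of $P-P_2$ at the closed point of $T$ is
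\begin{equation}\label{eq-diff}
\sum_{i=0}^\kappa E\cdot L^i\cdot L_2^{\kappa-i}.
\end{equation}
Each term is nonnegative, because $L$ and $L_2$ are nef over $T$. This proves the first two assertions.

The moduli stack of stable pairs has a finite cover by a projective scheme. After a further alteration, $(Y_2,\Delta_2)$ is pulled back from the family over a normalized component of this cover. For that family, by (C), $P$ is ample and $L$ is nef and relatively ample. So $L+aP$ is ample there.
\end{proof}

The rational case of the following proposition is the analogue for $P$ of the theorem of Filipazzi and Spicer.

\begin{prop}\label{semiample}
Let $\sigma$ be a simplex of Proposition~\ref{chambers} and $Y/Z_1$ the ample model for its interior. There are contractions $\mu\colon Z_1\to\widehat Z$ and $\nu\colon Y\to\widehat Y$ such that, for all real $b$ in the interior of $\sigma$ and all real $a>0$, the classes $P(b)$ and $L(b)+aP(b)$ are pull-backs of ample classes on $\widehat Z$ and $\widehat Y$ respectively.
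\end{prop}

\begin{proof}
Let $b,a$ be rational and $z\in Z_1$. By Proposition~\ref{minorant}, on a high model each of $P(b)$ and $L(b)+aP(b)$ is a semiample divisor plus an effective divisor missing the fiber over $z$. Since $z$ is arbitrary, both are semiample. Letting $a\to0$ and $b\to b^i$, we see that the divisors $L_i$ at the vertices are nef.

If $b,b'$ are real interior points, then $L(b)-\ep L(b')$ is a nonnegative combination of the $L_i$ for small $\ep>0$. Therefore $P(b)-\ep^{\kappa+1}P(b')$ is nef: its degree on a curve $C$ is a sum of intersection numbers of nef divisors on $Y_C$. It follows that the contractions $\mu,\nu$ defined by rational $(b,a)$ do not depend on $(b,a)$.

Using two values of $a$, we see that $L(b)$ and $P(b)$ descend separately to $\widehat Y$ for rational $b$. Being polynomials in $b$, they descend for real $b$ too, and likewise $P(b)$ descends to $\widehat Z$. By the previous paragraph with $b'$ rational, each of the two classes in the statement is an ample class plus a nef class.
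\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The point to watch is that the generic fiber need not acquire a polarization of bounded degree over any extension of bounded degree. We use transcendental extensions instead.

{\em Classifying map.\/}
Let $A$ be as in Definition~\ref{df-marked}, and put $A'=K_F+(d+2)A$. By Kodaira vanishing and Castelnuovo--Mumford regularity, every line bundle algebraically equivalent to $A'$ is very ample and has no higher cohomology. All the resulting embedded marked pairs are fibers of one log smooth family over a reduced scheme $\mathcal H$ of finite type. It is locally closed in a finite union of products of Hilbert schemes, and depends only on $d,r,c$.

Put $K=\C(Z)$. The Galois group of $K$ acts on the N\'eron--Severi group of $F$ through a finite group. The rank and the torsion of the N\'eron--Severi group are bounded, so this finite group has bounded order by Minkowski's theorem. Thus the class of $A'$ is invariant over an extension $K_1/K$ of bounded degree. The corresponding component $Q$ of the Picard scheme is a geometrically integral variety over $K_1$. Let $K'$ be the function field of $Q\times_KX_\eta$. Over $K'$ the generic fiber has a rational point, so the generic point of $Q$ is represented by a line bundle. A basis of its sections gives a $K'$-point of $\mathcal H$ inducing the base change of $(X_\eta,S_\eta)$. The algebraic closure of $K$ in $K'$ is $K_1$.

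{\em Universal good families.\/}
Let $U$ be a smooth irreducible open subset of $\mathcal H$. Compactify the family over $U$ to a marked fibration, and apply Proposition~\ref{chambers}. We get an alteration $Z^u$, a triangulated set $\fN^u$, and families $X^u_\sigma\to Y^u_\sigma\to Z^u$. Shrink $U$ so that, over $U$, the alteration is finite, all fibers of the $X^u_\sigma$ and $Y^u_\sigma$ are normal, and the fibers of $X^u_\sigma$ are wlc models of the given fibers for all $b\in\sigma$. The last condition need only be imposed at the vertices. By invariance of the numerical Kodaira dimension \cite[Theorem~1.8]{HMX13}, every fiber over $U$ has $\fN=\fN^u$. By Noetherian induction, $\mathcal H$ is a finite union of such strata $U$.

Our $K'$-point lies in one stratum. It lifts to $Z^u$ after an extension of $K'$ of bounded degree. So we obtain a smooth projective $Z'$ dominating $Z$ and a morphism $Z'\to Z^u$, such that the algebraic closure of $\C(Z)$ in $\C(Z')$ has degree at most some $e=e(d,r,c)$. By (C), the pull-back $X'_\sigma$ of $X^u_\sigma$ is a good family of $(X/Z,S)$ for all $b\in\sigma$.

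{\em Geography.\/}
By Proposition-Definition~\ref{pd}, the pull-back of $\Dmm(b)$ to $X'_\sigma$ is $\overline{M(b)}$. So $\Dmm$ is affine on $\sigma$. Take a rational triangulation of the cube which refines those of all the $\fN^u$, and a model of $X$ over which $\Dmm$ is stable at the finitely many vertices. This proves (1).

{\em Effectiveness.\/}
Fix $b,a$ and a stratum, and let $b$ lie in the interior of $\sigma$. Choose rational interior points $p_1,\dots,p_n$ such that a polynomial of degree $\le\kappa+1$ on $\sigma$ is determined by its values at them. Interpolation gives a real vector $(x,y)$ with
$$
M(b)+aP(b)\sim_\R\sum_jx_jM(p_j)+\sum_jy_jP(p_j)
$$
on $X^u_\sigma$. By Proposition~\ref{semiample}, every term comes from $\widehat Y$ and the sum is ample there. The same is true for vectors near $(x,y)$. Hence $(x,y)=\sum_k r_k(x^k,y^k)$, with $r_k>0$ and with integral vectors $(x^k,y^k)$ that give ample classes. Take these vectors so divisible that each $x^k_jM(p_j)$ is Cartier, each $y^k_jP(p_j)$ is a tensor power of the pairing of a Cartier multiple of $L(p_j)$, and the product over $j$ of all these line bundles is globally generated.

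These line bundles commute with the base change $Z'\to Z^u$. So the b-divisor
$$
\sF'_k=\sum_jx^k_j\Dmm(p_j)+\sum_jy^k_j\sP(p_j)
$$
of $X$ pulls back to the divisor of a rational section of a globally generated line bundle on $X'_\sigma$. By Lemma~\ref{descent}, $\sF_k=e!\,\sF'_k$ is b-free. Also $\Dmm(b)+a\sP(b)\sim_\R\sum(r_k/e!)\sF_k$, because this holds on $X'_\sigma$. The numbers $r_k/e!$ depend only on $b,a$ and the stratum, which proves (2). For rational $b,a$, apply the same argument to one sufficiently divisible multiple of $M(b)+aP(b)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
Let $Y/Z$ be a projective model of the lc model $Y_\eta$ of the generic fiber, and let $\sM$ be the moduli b-divisor on $Y$, with $q\sM$ b-free. Let $X_1\to Y_1\to Z_1$ be a good family over an alteration. Let $\Lambda$ be the pull-back of $|q\sM|$ to $Y_1$. Fix $z\in Z_1$, and choose $\sG$ general as in Proposition~\ref{stable}.

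The generic fiber of $(Y_1,\Delta)$ comes from a pair $(Y_\eta,\Delta_\eta)$ defined over $\C(Z)$. This pair is lc, and its log canonical divisor is ample of volume $v$. Its multiplicities are $1/q$ and those of the divisorial part. By the ACC for lc thresholds \cite[Theorem~1.1]{HMX14}, they lie in a DCC set depending only on $d,\Phi,q$. By \cite[Theorem~1.1]{HMX18}, such pairs are geometrically bounded, and only finitely many multiplicities occur. In particular there is a fixed $l$, divisible by $q$, with $l(K_{Y_\eta}+\Delta_\eta)$ Cartier.

A functorial log resolution of $(Y_\eta,\Delta_\eta)$ is defined over $\C(Z)$ and commutes with field extensions. By Noetherian induction it has bounded type. Mark it by grouping the components according to their multiplicities, with multiplicity $1$ for the exceptional divisors. Theorem~\ref{main}, (3) gives an integer $m$, depending only on $d,q,\Phi,v,a$, such that $m(\sD_\Delta+a\sP_\Delta)$ is b-free as a b-divisor of $Y$. We may assume that $m$ and $ma$ are divisible by $l^{d+1}$.

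The rational function realizing the equivalence (\ref{eq-delta}) can be taken in $\C(X)$, and the vector $\lambda$ can be taken over $\C(Z)$. So Proposition~\ref{minorant} gives a linear equivalence of b-divisors of $X$,
$$
m(\Dmm(b)+a\sP(b))\sim m(\sD_\Delta+a\sP_\Delta)+\sE,\qquad\sE\ge0,
$$
where the pull-back of $\sE$ to $X_1$ vanishes near the fiber over $z$. The pull-back of the left side is stable over $X_1$. Therefore every point of $X_1$ over $z$ is missed by the pull-back of some member of $|m(\Dmm(b)+a\sP(b))|$. The point $z$ is arbitrary and $m$ does not depend on it. So this linear system has no base points on a model of $X$ over which the b-divisor is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iitaka}]
All the quantities are unchanged by alterations of the base. So let $(X,B)\to Z$ be a dlt good family, obtained by the MMP from a semistable one. We use $\mu,\nu$ of Proposition~\ref{semiample}; note that $\dim\widehat Z=\kappa(P)$.

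{\em The equality $\kappa(L)=\kappa+\kappa(P)$.\/}
The map $\nu$ is finite on the fibers of $h$, and $\mu h$ factors through $\nu$. If $\mu$ contracts a curve $C$, then $(L+P)^{\kappa+1}\cdot Y_C=0$, so $\dim\nu(Y_C)=\kappa$. Hence $\dim\widehat Y=\kappa+\dim\widehat Z$. It is enough to show that $L-\ep P$ is pseudo-effective for some $\ep>0$, for then $L$ is big on $\widehat Y$. We use a variant of an argument of Viehweg.

Fix $\Delta$ as in Proposition~\ref{stable} and a log resolution $\rho\colon Y^\sharp\to Y$ of $(Y,\Delta)$. Let $\Theta$ be $1-\delta$ times the horizontal part of the sum of $\rho_*^{-1}\Delta$ and the reduced exceptional divisor. For small rational $\delta>0$, the divisor $K_{Y^\sharp}+\Theta$ is big over $Z$. Let $U\subset Z$ be a dense open set over which $\rho$ is a fiberwise log resolution of normal fibers and $\Delta$ has no vertical components. There is a rational $\alpha>0$ such that $(Y^\sharp_u,\Theta_u+\alpha G)$ is klt for all $u\in U$ and all effective $G\sim_\Q\rho^*L|_{Y^\sharp_u}$, since the multiplicities of such $G$ are bounded by their degree. Let $\Sigma\subsetneq Y$ be a closed set containing $h^{-1}(Z\setminus U)$, $\Supp\Delta$, and the images of the exceptional locus of $\rho$ and of the relative stable base locus of $K_{Y^\sharp}+\Theta+\alpha\rho^*L$.

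Let $C$ be the normalization of a curve of $Y$ not contained in $\Sigma$, with $P\cdot C>0$. It defines a section of $Y_C\to C$. Let $v$ be the Iitaka volume, and let $D$ be a $\Q$-divisor on $C$ with $0<\deg D<(P\cdot C)/((\kappa+1)v)$. By Siu's inequality $L-D$ is big on $Y_C$. Choose $0\le G\sim_\Q L-D$, and put
$$
N'=K_{Y_C/C}+\Delta_C+\alpha G\sim_\Q(1+\alpha)L-\alpha D.
$$
Let $\sN$ be the maximal moduli part over $C$ of the klt generic fiber of $(Y^\sharp_C,\Theta_C+\alpha\rho^*G)$. It is b-nef by Proposition~\ref{semiample}, and $\sN\le\overline{N'}$ by Lemma~\ref{compare}. The horizontal components of the difference lie over $\Sigma$. So $N'$ has nonnegative degree on the section. Letting $\deg D$ tend to its bound gives
$$
L\cdot C\ge\frac{\alpha}{(1+\alpha)(\kappa+1)v}\,P\cdot C.
$$
This also holds if $P\cdot C=0$, so it holds for all curves not in $\Sigma$. Pseudo-effectivity follows from \cite{BDPP}.

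{\em Reduction to the source\/} (cf.\ \cite{FG}).
Let $V$ be minimal among $X$ and the lc centers dominating $Y$. By adjunction $(V,B_V)\to Z$ is locally stable. Its fibers are reduced, so after an \'etale base change we may assume them connected. Then it is a good family, and $K_{V/Z}+B_V=M|_V$. Its ample model is finite over $Y$, so its class $P$ is a positive multiple of that of $X$. Thus we may assume that $V=X$, that is, $(X,B)$ is klt over the generic point of $Y$.

Since $\sP$ commutes with dominant base change, $\kappa(P)\le\Var$. For the opposite inequality replace $Z$ by the geometric generic fiber of $\mu$, and $\C$ by $\overline{\C(\widehat Z)}$. It remains to prove that $P\sim_\Q0$ implies $\Var=0$.

{\em The lc models are constant.\/}
Let $P\sim_\Q0$. Proposition~\ref{minorant} gives $\sP_\Delta=\overline P\sim_\Q0$. By (C), after an alteration the stable family $(Y_2,\Delta_2)$ is a product $(Y_0,\Delta_0)\times Z$. All terms of (\ref{eq-diff}) vanish, so the effective divisor $E=L-L_2$ is exceptional over $Y_2$. It is also nef over $Y_2$, hence $E=0$. Therefore $(Y,\Delta)=(Y_0,\Delta_0)\times Z$, and $M$ comes from $Y_0$.

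Put $k_0=\C(Y_0)$, and let $(X^0,B^0)\to Z^0=Z\times\Spec k_0$ be the restriction of $g$ over the generic point of $Y_0$. Its generic fiber is klt, and $K_{X^0/Z^0}+B^0\sim_\Q0$. Its divisorial part is zero, since $\Bdiv\le\Delta$. In particular it is locally stable over the codimension $1$ points of $Z^0$, and its moduli part has Iitaka dimension $0$. By \cite[Theorem~3.3]{Am}, it is \'etale locally trivial over a dense open set $U\subset Z^0$.

{\em The minimal models are constant.\/}
Take a general point $z_0\in Z(\C)$; it defines a $k_0$-point of $U$. Let $(F_0,B_0)$ be the fiber over it, and let $A$ be a relatively ample line bundle. The group $\Aut^0(F_0,B_0)$ is an abelian variety of dimension $h^1(\sO_{F_0})$ \cite{Am,Xu}, so $A$ defines an isogeny from it to $\Pic^0F_0$. Hence the isomorphisms from $(F_0,B_0,A)$ to the polarized fibers form a finite \'etale cover $I\to U$.

We claim that $I$ is unramified at every codimension $1$ point of $Z^0$. Work over $\overline{k_0}$, and let $T'$ be the spectrum of a valuation ring above that point in a Galois cover trivializing $I$. An element $\gamma$ of the inertia group acts trivially on the special fiber of $X^0_{T'}$. On the special fiber of $F_0\times T'$ it acts by its monodromy. By Lemma~\ref{compare} these two models, with their special fibers added to the boundaries, are crepant. The second is plt, so its special fiber is the only lc place. Hence the two special fibers are equivariantly birational, and the monodromy of $\gamma$ is trivial. This proves the claim.

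By purity $I$ extends to a finite \'etale cover of $Z^0$. The component containing the identity of $F_0$ has a rational point over $z_0$. Since $\pi_1(Z^0)=\pi_1(Z)\times\Gal(\overline{k_0}/k_0)$, this component comes from an \'etale cover of $Z$. After that base change we get a birational map $X\dashrightarrow X_{z_0}\times Z$ over $Y$, which is an isomorphism of pairs over $U$ and the identity over $z_0$.

Let $mM$ be free and $0\ne\omega\in H^0(X,mM)$, viewed as a relative pluricanonical form. Let $\omega_0$ be the constant form on $X_{z_0}\times Z$ given by $\omega|_{X_{z_0}}$. Both trivialize $m(K+B)$ on the generic fiber of $g$, so $u=\omega/\omega_0\in\C(Y)$. By Lemma~\ref{compare}, $u$ has neither zeros nor poles on $Z^0$. So $u\in k_0$, and evaluation at $z_0$ gives $u=1$. Thus the two families have the same base point free system of relative log pluricanonical forms. They are therefore crepant, and $\Var=0$.
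\end{proof}

One problem is not solved here. We do not prove the effective adjunction conjecture of \cite{PSh} for unbounded Calabi--Yau fibers of dimension $\ge3$. It is the case $\kappa=0$ of the statement in Corollary~\ref{cor-volume}. By Theorem~\ref{volume}, it is the only remaining obstruction to that statement in every Kodaira dimension.

\end{document}
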